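\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{tikz-cd}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\wt}{\widetilde}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Hs}{\mathbb{H}_5}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ch}{\mathrm{ch}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
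\DeclareMathOperator{\cok}{cok}

\begin{document}

\title{Quotients of the bidisk in $\PP^4$ from curves of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that $\PP^4$ contains smooth surfaces of general type with non-negative signature. More precisely, we attach to every smooth curve of genus two a smooth surface of degree $30$ in $\PP^4$ whose universal cover is the bidisk. The surface is built from the theta divisor of a flat bundle with Heisenberg monodromy, and the absence of double points is deduced from the Bogomolov inequality on an abelian surface. We also prove that $13/7$ is a limit point of the Chern ratios of smooth surfaces in $\PP^4$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every smooth projective surface embeds into $\PP^5$. However, few surfaces embed into $\PP^4$, and it is a classical problem to understand which Chern numbers and which topological types occur among them.

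For abstract minimal surfaces of general type, the Chern ratios $c_1^2/c_2$ are dense in $[1/5,3]$ by \cite{Som84}. For surfaces in $\PP^4$, the lower part of this range is controlled by the theorem of Ellingsrud and Peskine \cite{EP89}, which implies that the ratios do not accumulate below $1$. Much less is known about the upper part, and in particular about surfaces whose signature $\sigma=(c_1^2-2c_2)/3$ is non-negative. The classical smooth surfaces in $\PP^4$ with $\sigma\geq 0$ are
\begin{enumerate}
    \item planes and projected Veronese surfaces, which are isomorphic to $\PP^2$,
    \item quadrics and cubic scrolls, which are $\PP^1$-bundles over $\PP^1$,
    \item quintic elliptic scrolls, whose universal cover is $\PP^1\times\CC$, and
    \item abelian surfaces \cite{HM73} and bielliptic surfaces \cite{Ser90,ADHPR93} of degree $10$, whose universal cover is $\CC^2$.
\end{enumerate}

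None of these is of general type, and the standard constructions of surfaces of general type in $\PP^4$ give negative signature (see Appendix \ref{appendix-A}). This raises the question of whether $\PP^4$ contains a smooth surface of general type with $\sigma\geq 0$ and, more specifically, a compact quotient of a bounded symmetric domain. Our first main theorem answers both questions affirmatively.

\begin{theorem}[{Theorem \ref{thm-main}}]\label{thm-intro-main}
Let $C$ be any smooth projective curve of genus two. Then there exist a smooth curve $C'$ of genus two and a connected \'etale cover $S\to C\times C'$ of degree $25$ such that $S$ embeds into $\PP^4$ with degree $30$ and sectional genus $66$. In particular, $S$ is a compact quotient of the bidisk with $c_1^2=2c_2=200$.
\end{theorem}

\subsection*{Heisenberg bundles and theta divisors}

We prove Theorem \ref{thm-intro-main} by sweeping out $S$ with a complete family of pairwise disjoint curves in $\PP^4$, parameterized by line subbundles of a flat bundle on $C$.

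More precisely, let $\Hs\subset\mathrm{GL}(V)$ be the Heisenberg group of order $125$ acting on $V=\CC^5$, and let $G\cong(\ZZ/5)^2$ be its image in $\mathrm{PGL}(V)$. A surjection $\rho\colon\pi_1(C)\to\Hs$ defines a flat bundle $W$ of rank $5$ on $C$ and an \'etale $G$-cover $\wt C\to C$ which trivializes $\PP(W)$. If $L$ is a line bundle of degree one on $C$, then a non-zero section of $W\otimes L$ vanishes nowhere, so it gives a morphism $\wt C\to\PP(V)=\PP^4$. Such line bundles form the theta locus
\[D=\{L\in\Pic^1(C)\mid H^0(W\otimes L)\neq 0\}.\]
We require $\rho$ to be \emph{transcendental} (cf.~Definition \ref{def-trans}), which can be arranged for every $C$.

\begin{theorem}[{Proposition \ref{prop-theta-smooth} and Theorem \ref{thm-embedding}}]\label{thm-intro-embedding}
Let $\rho$ be transcendental. Then $D$ is a smooth curve of genus $26$, and each $L\in D$ determines a unique morphism $\varphi_L\colon\wt C\to\PP^4$ as above. The morphism
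\begin{align*}
\wt C\times D&\longrightarrow\PP^4\\
(x,L)&\longmapsto\varphi_L(x)
\end{align*}
is invariant under a free action of $G$ and induces a closed embedding of $S=(\wt C\times D)/G$.
\end{theorem}

The main difficulty is to exclude double points, since a map from a surface to $\PP^4$ is expected to have finitely many of them. To this end, we regard $\wt C$ as a curve in an abelian surface $B$. After a translation, each pair $(x,L)$ becomes a quotient of $V^{\vee}\otimes\oh_B$ supported on a curve through the origin. Two pairs with the same image in $\PP^4$ would then give a rank $5$ subsheaf of $V^{\vee}\otimes\oh_B$ with negative discriminant. On the other hand, the transcendence of $\rho$ forces this subsheaf to be semistable.

\subsection*{Chern ratios}

Taking preimages under finite self-maps of $\PP^4$ turns one smooth surface into a sequence of surfaces of unbounded degree. For the abelian surfaces of degree $10$, the Chern ratios of this sequence tend to $5/3$, which is the largest limit we have found in the literature. Our surfaces give a larger one.

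\begin{theorem}[{Theorem \ref{thm-ratio}}]\label{thm-intro-ratio}
For every $k\geq 1$, there is a smooth surface of general type of degree $30k^2$ in $\PP^4$ with
\[\frac{c_1^2}{c_2}=\frac{39k^2-50k+15}{21k^2-25k+6}.\]
In particular, $13/7$ is a limit point of the Chern ratios of smooth surfaces in $\PP^4$.
\end{theorem}

We do not decide whether a smooth surface of general type in $\PP^4$ can have strictly positive signature, and in particular whether it can be a ball quotient.

\subsection*{Related work}

Constructions of smooth surfaces in $\PP^4$ by syzygies and liaison are surveyed in \cite{DP95}, and Chern ratios in codimension two are studied in \cite{Cha96}. The surfaces in Theorem \ref{thm-intro-main} are isogenous to a product in the sense of \cite{Cat00}.

The use of $\Hs$ in the geometry of $\PP^4$ goes back to Horrocks and Mumford \cite{HM73}. Heisenberg invariant surfaces were investigated further in \cite{ADHPR93,ADHPR97}, and higher-dimensional analogs of the surfaces of degree $10$ are constructed in \cite{CH99}. These are the constructions closest to ours. We note in passing that our surfaces have irregularity $4$, while the irregular surfaces listed in \cite{ADHPR97,AR05} have irregularity at most $2$.

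The idea of separating points by means of the Bogomolov inequality is due to Reider \cite{Rei88}. We apply it on an auxiliary abelian surface rather than on the surface to be embedded, and to kernel sheaves of the kind used in \cite{Laz86}. The fact that twisted sheaves of minimal rank are automatically stable is well known, see \cite{HS05,Yos06}, and Lemma \ref{lem-rank} is its equivariant form. Theta divisors of vector bundles on curves were introduced in \cite{Ray82}.

\subsection*{Plan of the paper}
In Section \ref{sec-prelim}, we collect the facts we need about surfaces in $\PP^4$, abelian surfaces, and theta divisors. In Section \ref{sec-bundles}, we introduce Heisenberg bundles on curves of genus two and prove the key surjectivity statement, Proposition \ref{prop-key}. In Section \ref{sec-embedding}, we show that the theta divisor is smooth and prove Theorem \ref{thm-embedding}. In Section \ref{sec-invariants}, we compute the invariants and prove Theorems \ref{thm-main} and \ref{thm-ratio}. In Appendix \ref{appendix-A}, we record the signature of the classical examples for comparison.

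\subsection*{Notation and conventions} \leavevmode
\begin{itemize}
    \item We work over $\CC$. We set $\xi=e^{2\pi i/5}$ and denote by $\mu_5$ the group it generates.
    \item For a vector space or a vector bundle $E$, we denote by $\PP(E)$ the space of lines in $E$.
    \item For a smooth surface in $\PP^4$, we denote by $H$, $K$, $N$, and $d$ its hyperplane class, canonical class, normal bundle, and degree.
    \item Translation by a point $x$ of an abelian surface is denoted by $t_x$.
    \item A sheaf on a closed subscheme is identified with its push-forward to the ambient scheme.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

In this section, we state the standard results that will be used later.

\subsection{Surfaces in $\PP^4$}
For a smooth surface $S\subset\PP^4$, we have $c_1(N)=K+5H$ and $c_2(N)=d^2$. The second equality is equivalent to the double point formula
\begin{equation}\label{eq-dp}
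d^2-10d-5H.K-2K^2+12\chi(\oh_S)=0,
\end{equation}
see \cite[Appendix A, Example 4.1.3]{Har77}. Applying $\ch_2$ to the normal bundle sequence, we also get
\begin{equation}\label{eq-sign}
3\sigma(S)=5d-\big(c_1(N)^2-2c_2(N)\big).
\end{equation}

\subsection{Abelian surfaces}\label{subsec-abelian}
Let $X=\CC^2/\Gamma$ be an abelian surface. We identify $H^2(X,\ZZ)$ with the group of integral alternating forms on $\Gamma$. The N\'eron--Severi group $\NS(X)$ consists of the forms of type $(1,1)$ and has rank at most $4$. We use the following facts.
\begin{enumerate}
    \item Let $M$ be a line bundle on $X$ with first Chern class $\eta$, and let $v\in\CC^2$. Then $t_v^*M\cong M$ if and only if $\eta(v,\Gamma)\subset\ZZ$. For two such vectors $v,v'$, the commutator of lifts of $t_v$ and $t_{v'}$ to $M$ is $\exp(\pm2\pi i\,\eta(v,v'))$, where the sign depends only on conventions (cf.~\cite[Section 2.4 and Proposition 6.3.1]{BL04}).
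    \item An effective divisor on $X$ with self-intersection $2$ is either a smooth curve of genus two or a sum of two elliptic curves meeting transversally at one point (cf.~\cite[Corollary 11.8.2]{BL04}).
    \item If $F$ is a torsion-free sheaf of rank $r$ on $X$ which is slope semistable with respect to some ample class, then it satisfies the Bogomolov inequality \cite[Theorem 3.4.1]{HL10}
    \begin{equation}\label{eq-bog}
    c_1(F)^2-2r\,\ch_2(F)\geq 0.
    \end{equation}
\end{enumerate}
Note also that $\ch_2(F)=\chi(F)$ for every coherent sheaf $F$ on $X$.

\subsection{Theta divisors}\label{subsec-theta}
Let $C$ be a smooth curve of genus two, and let $\theta$ be the class of the principal polarization on $\Pic^1(C)$. Let $W$ be a vector bundle of rank $r$ and degree $0$ on $C$. Locally on $\Pic^1(C)$, the spaces $H^0(W\otimes L)$ and $H^1(W\otimes L)$ are the kernel and the cokernel of a square matrix of regular functions.

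If $H^0(W\otimes L)=0$ for some $L$, then the determinants of these matrices define the \emph{theta divisor} $D_W$. It is an effective divisor of class $r\theta$, supported on the set where $H^0(W\otimes L)\neq 0$ (cf.~\cite[Section 1.8]{Ray82}). By construction, the multiplicity of $D_W$ at $L$ is at least $h^0(W\otimes L)$, and $D_{W\otimes P}=t_P^*D_W$ for $P\in\Pic^0(C)$.

Let $\cL$ be the Poincar\'e bundle on $C\times\Pic^1(C)$, normalized to be trivial on $\{c\}\times\Pic^1(C)$ for a point $c\in C$. By \cite[Chapter VIII, Section 2]{ACGH85}, for any curve $D\subset\Pic^1(C)$ we have
\begin{equation}\label{eq-poincare}
c_1(\cL|_{C\times D})^2=-2\,\theta.D.
\end{equation}

\subsection{The Heisenberg group}
Let $V=\CC^5$ with basis $(e_j)_{j\in\ZZ/5}$. The Heisenberg group $\Hs\subset\mathrm{GL}(V)$ is generated by
\[\mathsf{s}\colon e_j\mapsto e_{j+1},\qquad \mathsf{t}\colon e_j\mapsto\xi^je_j.\]
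It has order $125$ and acts irreducibly on $V$. Its center is the group $\mu_5$ of scalars, and the quotient $G:=\Hs/\mu_5\cong\FF_5^2$ acts on $\PP^4=\PP(V)$. We write $G$ additively. If $h,h'\in\Hs$ lift $g,g'\in G$, then
\[hh'=\xi^{\omega(g,g')}h'h\]
for a non-degenerate alternating form $\omega\colon G\times G\to\FF_5$.

\section{Heisenberg bundles on curves of genus two}\label{sec-bundles}

In this section, we study the equivariant curves in $\PP^4$ attached to a curve of genus two.

We fix a smooth projective curve $C$ of genus two and an Abel--Jacobi embedding of $C$ into its Jacobian $A=\CC^2/\Lambda$, where $\Lambda=H_1(C,\ZZ)$. A surjection $\rho\colon\pi_1(C)\to\Hs$ induces a surjection $\bar\rho\colon\Lambda\to G$, hence a non-zero class
\[w_\rho:=\bar\rho^{\,*}\omega\in H^2(A,\FF_5).\]

\begin{definition}\label{def-trans}
We say that $\rho$ is \emph{transcendental} if $w_\rho$ is not in the image of $\NS(A)\to H^2(A,\FF_5)$.
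\end{definition}

\subsection{Basic properties}

We first check that this condition puts no restriction on the curve.

\begin{lemma}\label{lem-exist}
There exists a transcendental surjection $\rho\colon\pi_1(C)\to\Hs$.
\end{lemma}

\begin{proof}
Choose standard generators $a_1,b_1,a_2,b_2$ of $\pi_1(C)$, with the relation $[a_1,b_1][a_2,b_2]=1$. We obtain five surjections by sending $(a_1,b_1,a_2,b_2)$ to
\[(\mathsf s,1,\mathsf t,1),\quad(\mathsf s,1,1,\mathsf t),\quad(1,\mathsf s,\mathsf t,1),\quad(1,\mathsf s,1,\mathsf t),\quad(\mathsf s,\mathsf t,\mathsf t,\mathsf s).\]
Up to sign, their classes in the dual basis are
\[a_1^*\wedge a_2^*,\quad a_1^*\wedge b_2^*,\quad b_1^*\wedge a_2^*,\quad b_1^*\wedge b_2^*,\quad(a_1^*+b_2^*)\wedge(b_1^*+a_2^*).\]
These are linearly independent over $\FF_5$, since only the last one involves $a_1^*\wedge b_1^*$. The image of $\NS(A)$ has dimension at most $4$, so it misses one of them.
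\end{proof}

From now on, we fix a transcendental $\rho$ and set $w:=w_\rho$. Let
\[\wt\Lambda:=\ker\bar\rho,\qquad B:=\CC^2/\wt\Lambda.\]
We identify $G$ with the kernel $\Lambda/\wt\Lambda$ of the isogeny $B\to A$. The preimage $\wt C\subset B$ of $C$ is the connected \'etale $G$-cover defined by $\bar\rho$. It has genus $26$ and $\wt C^2=50$. We denote by $C_\rho\to C$ the \'etale $\Hs$-cover defined by $\rho$, so that $C_\rho\to\wt C$ has degree $5$.

The \emph{Heisenberg bundle} of $\rho$ is the flat bundle
\[W:=(C_\rho\times V)/\Hs\]
on $C$. Thus, for a line bundle $L$ on $C$, a section of $W\otimes L$ is a section $s$ of $V\otimes L$ on $C_\rho$ such that $s(\gamma x)=\rho(\gamma)s(x)$ for all $\gamma\in\pi_1(C)$.

\begin{lemma}\label{lem-no-section}
We have $H^0(W\otimes M)=0$ for every line bundle $M$ of degree $0$ on $C$. Hence a non-zero section of $W\otimes L$ with $L\in\Pic^1(C)$ vanishes nowhere.
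\end{lemma}

\begin{proof}
Suppose that $W\otimes M$ has a non-zero section. Then the pull-back of $M$ to $C_\rho$ is effective of degree $0$, hence trivial. So the section has the form $v\otimes m$, where $0\neq v\in V$ and $m$ is a trivialization. By equivariance, the line $\CC v$ is $\Hs$-invariant, which contradicts the irreducibility of $V$. For the second statement, take $M=L(-c)$ with $c\in C$.
\end{proof}

Since $\PP(W)=(\wt C\times\PP^4)/G$, line subbundles $L^{-1}\subset W$ correspond bijectively to $G$-equivariant morphisms $\varphi\colon\wt C\to\PP^4$, and the same holds in families. The line bundles $\varphi^*\oh(1)$ and $L$ have the same pull-back to $C_\rho$, so $\deg\varphi^*\oh(1)=25\deg L$.

\begin{definition}
A \emph{Heisenberg curve} is a $G$-equivariant morphism $\varphi\colon\wt C\to\PP^4$ with $\deg\varphi^*\oh(1)=25$.
\end{definition}

By Lemma \ref{lem-no-section}, Heisenberg curves correspond bijectively to pairs $(L,[s])$ with $L\in\Pic^1(C)$ and $[s]\in\PP(H^0(W\otimes L))$. Since $G$ is abelian, it acts on the set of Heisenberg curves by
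\[g\varphi:=g\circ\varphi=\varphi\circ t_g.\]
For $g\in G$, let $P_g\in\Pic^0(C)$ be the flat line bundle defined by the character $\gamma\mapsto\xi^{\omega(g,\bar\rho(\gamma))}$. The map $g\mapsto P_g$ is an injective homomorphism, and we denote its image by $G'$.

\begin{lemma}\label{lem-action}
For every $g\in G$, we have $W\cong W\otimes P_g$. If a Heisenberg curve $\varphi$ lies over $L\in\Pic^1(C)$, then $g\varphi$ lies over $L\otimes P_g$.
\end{lemma}

\begin{proof}
Let $h\in\Hs$ be a lift of $g$. If $s(\gamma x)=\rho(\gamma)s(x)$, then
\[hs(\gamma x)=\xi^{\omega(g,\bar\rho(\gamma))}\rho(\gamma)\,hs(x).\]
So $s\mapsto hs$ defines an isomorphism $W\to W\otimes P_g$. If $s\in H^0(W\otimes L)$ defines $\varphi$, then $hs$ defines $g\varphi$.
\end{proof}

\subsection{Interlude: equivariant sheaves on $B$}

The group $\Hs$ acts on $B$ through the translations by $G$. By an \emph{equivariant sheaf}, we mean an $\Hs$-linearized coherent sheaf on $B$ on which each $z\in\mu_5$ acts as multiplication by $z^{-1}$. The basic example is $V^{\vee}\otimes\oh_B$. Invariant subsheaves and quotients of an equivariant sheaf are equivariant, and so are its pull-backs under translations.

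\begin{lemma}\label{lem-rank}
The rank of a torsion-free equivariant sheaf is divisible by $5$. In particular, a torsion-free equivariant sheaf of rank $5$ is slope semistable with respect to any ample class.
\end{lemma}

\begin{proof}
Let $F$ be a torsion-free equivariant sheaf of rank $r$. Then $M:=(\wedge^rF)^{\vee\vee}$ is an $\Hs$-linearized line bundle on which $z\in\mu_5$ acts as $z^{-r}$. Let $\eta=c_1(M)$. By Section \ref{subsec-abelian}(1), we have $\eta(\Lambda,\wt\Lambda)\subset\ZZ$ and
\[\exp\big(2\pi i\,\eta(\lambda,\lambda')\big)=\xi^{\pm r\,w(\lambda,\lambda')}\quad\text{for all }\lambda,\lambda'\in\Lambda,\]
with a fixed sign. Since $5\Lambda\subset\wt\Lambda$, the form $5\eta$ is integral on $\Lambda$. It is of type $(1,1)$, so it belongs to $\NS(A)$, and its reduction modulo $5$ is $\pm rw$. As $\rho$ is transcendental, $r$ is divisible by $5$.

Translations preserve slopes. Hence the maximal destabilizing subsheaf of $F$ is $\Hs$-invariant by its uniqueness. If $r=5$, this subsheaf has rank $5$ by the first part, which means that $F$ is semistable.
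\end{proof}

The following consequence is the key to the whole construction.

\begin{proposition}\label{prop-key}
Let $Q$ be an equivariant sheaf with $\ch(Q)=(0,2[\wt C],0)$, and let
\[\psi\colon V^{\vee}\otimes\oh_B\to Q\]
be an equivariant morphism whose cokernel has finite support. Then $\psi$ is surjective.
\end{proposition}

\begin{proof}
Let $\ell$ be the length of $\cok(\psi)$. The sheaf $\ker(\psi)$ is torsion-free and equivariant, with
\[\ch(\ker(\psi))=(5,-2[\wt C],\ell).\]
It is semistable by Lemma \ref{lem-rank}. So \eqref{eq-bog} gives
\[0\leq 4\,\wt C^2-10\ell=200-10\ell,\]
i.e.~$\ell\leq 20$. On the other hand, $\cok(\psi)$ is equivariant and $G$ acts freely on $B$, so $\ell$ is divisible by $25$. Thus $\ell=0$.
\end{proof}

\subsection{Intersections of Heisenberg curves}

Let $\varphi$ be a Heisenberg curve and $x\in\wt C$. Pulling back the tautological quotient on $\PP^4$ by $\varphi$ and then translating, we obtain an equivariant surjection
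\begin{equation}\label{eq-quotient}
V^{\vee}\otimes\oh_B\twoheadrightarrow Q_{x,\varphi}:=t_x^*\,\varphi^*\oh(1).
\end{equation}
Here $Q_{x,\varphi}$ is a line bundle of degree $25$ on the curve $\wt C-x$ of genus $26$. Therefore,
\begin{equation}\label{eq-ch}
\ch(Q_{x,\varphi})=(0,[\wt C],0).
\end{equation}
The curve $\wt C-x$ passes through $0\in B$, and the fiber of \eqref{eq-quotient} at $0$ is the one-dimensional quotient of $V^{\vee}$ corresponding to the point $\varphi(x)\in\PP^4$.

\begin{proposition}\label{prop-separate}
Let $\varphi_1,\varphi_2$ be Heisenberg curves and $x_1,x_2\in\wt C$. Then $\varphi_1(x_1)=\varphi_2(x_2)$ if and only if $(x_2,\varphi_2)=(x_1-g,g\varphi_1)$ for some $g\in G$.
\end{proposition}

\begin{proof}
One direction follows from $(g\varphi_1)(x_1-g)=\varphi_1(x_1)$. For the converse, suppose that $\varphi_1(x_1)=\varphi_2(x_2)$ and that no such $g$ exists. If $x_1-x_2=g\in G$, we replace $(x_1,\varphi_1)$ with $(x_1-g,g\varphi_1)$. Thus we may assume that either
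\begin{enumerate}
    \item $x_1-x_2\notin G$, or
    \item $x_1=x_2$ and $\varphi_1\neq\varphi_2$.
\end{enumerate}
Consider the equivariant morphism
\[\psi\colon V^{\vee}\otimes\oh_B\to Q_{x_1,\varphi_1}\oplus Q_{x_2,\varphi_2}\]
whose components are given by \eqref{eq-quotient}.

In case (1), the irreducible curves $\wt C-x_1$ and $\wt C-x_2$ are distinct, because $C\subset A$ is a principal polarization and is not preserved by any non-zero translation. So $\psi$ is surjective outside their intersection, which is finite. In case (2), the two sheaves have the same support, and $\psi$ is surjective at $y-x_1$ for every $y\in\wt C$ with $\varphi_1(y)\neq\varphi_2(y)$. This excludes only finitely many points. Hence in both cases $\psi$ is surjective by \eqref{eq-ch} and Proposition \ref{prop-key}.

However, since $\varphi_1(x_1)=\varphi_2(x_2)$, the fiber of $\psi$ at $0$ is a map $V^{\vee}\to\CC^2$ of rank one. This is a contradiction.
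\end{proof}

\section{Theta divisors and the embedding}\label{sec-embedding}

In this section, we determine the family of all Heisenberg curves and show that it sweeps out a smooth surface. We keep the notation of Section \ref{sec-bundles}.

\subsection{The theta divisor}

We start by showing that a general line bundle carries no Heisenberg curve.

\begin{lemma}\label{lem-theta-exists}
We have $H^0(W\otimes L)=0$ for a general $L\in\Pic^1(C)$.
\end{lemma}

\begin{proof}
Otherwise, by semicontinuity, $H^0(W\otimes L)\neq0$ for all $L\in\Pic^1(C)$. Then the Quot scheme of rank one subsheaves of degree $-1$ of $W$ surjects onto $\Pic^1(C)$, so it contains an integral projective surface $T$. By Lemma \ref{lem-no-section}, the universal subsheaf on $C\times T$ is a subbundle. It defines a morphism $\Phi\colon\wt C\times T\to\PP^4$ such that the maps $\Phi(-,t)$ are pairwise distinct Heisenberg curves.

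By Proposition \ref{prop-separate}, the morphism $\Phi(x,-)\colon T\to\PP^4$ is injective for each $x\in\wt C$, so its image $T_x$ is a projective surface. The same proposition shows that $T_{x_1}\cap T_{x_2}=\varnothing$ when $x_1-x_2\notin G$. This is impossible, since any two projective surfaces in $\PP^4$ meet.
\end{proof}

Thus $W$ has a theta divisor $D:=D_W\subset\Pic^1(C)$ of class $5\theta$. By Lemma \ref{lem-action}, the divisor $D$ is invariant under translation by $G'$.

\begin{proposition}\label{prop-theta-smooth}
We have
\begin{enumerate}
    \item $C':=D/G'$ is a smooth curve of genus two,
    \item $D$ is a smooth connected curve of genus $26$, and
    \item $h^0(W\otimes L)=1$ for every $L\in D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Using a base point and the principal polarization, we identify $\Pic^1(C)$ and $\Pic^0(C)$ with $A$. Up to sign, the point $v\bmod\Lambda$ then corresponds to the flat line bundle with character $\exp(2\pi i\,\theta(v,-))$. Write $G'=\Lambda'/\Lambda$ for a lattice $\Lambda\subset\Lambda'\subset\frac15\Lambda$, and let $\nu\colon A\to A/G'$ be the quotient map.

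The group $G'$ consists of all characters of $\Lambda/\wt\Lambda$. Hence the planes $5\Lambda'/5\Lambda$ and $\wt\Lambda/5\Lambda$ are orthogonal complements of each other in $\Lambda/5\Lambda$ with respect to $\theta$. Since $D=\nu^*C'$, the form $5\theta$ is integral on $\Lambda'$, which means that $5\Lambda'/5\Lambda$ is isotropic. So this plane equals its own orthogonal complement, and we obtain
\begin{equation}\label{eq-lattice}
5\Lambda'=\wt\Lambda.
\end{equation}

We have $C'^2=D^2/25=2$. If (1) fails, then by Section \ref{subsec-abelian}(2) we have $C'=E_1+E_2$ for two elliptic curves with $E_1.E_2=1$. Let $\eta\in\NS(A)$ be the class of $\nu^*E_1$. It is integral on $\Lambda'$, so $\eta(\wt\Lambda,\Lambda)\subset5\ZZ$ by \eqref{eq-lattice}. Thus the reduction of $\eta$ modulo $5$ comes from an alternating form on $\Lambda/\wt\Lambda\cong\FF_5^2$, and is a multiple of $w$. As $\rho$ is transcendental, this multiple is zero, i.e.~$\eta$ is divisible by $5$ in $H^2(A,\ZZ)$.

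Now $\nu^*E_1$ is a disjoint union of $n$ translates of an elliptic curve $F\subset A$. The class of $F$ is primitive, so $5$ divides $n$. Moreover,
\[n\,(C.F)=\theta.\eta=\tfrac15\,\nu^*C'.\nu^*E_1=5.\]
Hence $C.F=1$. Then the projection from $C$ to the elliptic curve $A/F$ has degree one, which is absurd. This proves (1).

The divisor $D$ is ample, hence connected, and it is \'etale of degree $25$ over $C'$. This gives (2). Finally, (3) follows from (2), since $h^0(W\otimes L)$ is at most the multiplicity of $D$ at $L$.
\end{proof}

\subsection{The embedding}

By Proposition \ref{prop-theta-smooth}(3), there is exactly one Heisenberg curve $\varphi_L$ over each $L\in D$. These curves form an algebraic family. Indeed, let $p_1,p_2$ be the projections of $C\times D$, and let $\cL$ be the restriction of the normalized Poincar\'e bundle. By Grauert's theorem,
\[\cM:=p_{2*}(p_1^*W\otimes\cL)\]
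is a line bundle on $D$ whose formation commutes with base change. We set
\begin{equation}\label{eq-N}
\cN:=\cL\otimes p_2^*\cM^{-1}.
\end{equation}
By Lemma \ref{lem-no-section}, the evaluation map makes $\cN^{-1}$ a subbundle of $p_1^*W$. It defines a morphism
\[\wt f\colon\wt C\times D\to\PP^4,\qquad(x,L)\mapsto\varphi_L(x).\]

Let $G$ act on $\wt C\times D$ by $g\cdot(x,L):=(x-g,L\otimes P_g)$. This action is free, so
\[S:=(\wt C\times D)/G\]
is a smooth connected projective surface. By Lemma \ref{lem-action}, we have $\varphi_{L\otimes P_g}=g\varphi_L$. Hence $\wt f$ is $G$-invariant and descends to a morphism $f\colon S\to\PP^4$.

\begin{theorem}\label{thm-embedding}
The morphism $f\colon S\to\PP^4$ is a closed embedding.
\end{theorem}

\begin{proof}
By Proposition \ref{prop-separate}, the fibers of $\wt f$ are exactly the $G$-orbits, so $f$ is injective. As $S$ is projective and $\wt C\times D\to S$ is \'etale, it remains to show that the differential of $\wt f$ is injective at every point.

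Let $T:=\Spec\CC[\epsilon]/(\epsilon^2)$, and let $(x_T,L_T)\colon T\to\wt C\times D$ be a tangent vector at a point $(x,L)$ such that $\wt f\circ(x_T,L_T)\colon T\to\PP^4$ is constant. We show in three steps that $x_T$ and $L_T$ are constant.

Let $\varphi_T\colon\wt C\times T\to\PP^4$ be the family of Heisenberg curves given by $L_T$. Performing the construction \eqref{eq-quotient} over $T$, we obtain a $T$-flat equivariant quotient
\begin{equation}\label{eq-family}
V^{\vee}\otimes\oh_{B\times T}\twoheadrightarrow\cQ:=t_{x_T}^*\,\varphi_T^*\oh(1),
\end{equation}
which deforms $Q:=Q_{x,\varphi_L}$. We regard $\cQ$ as an equivariant sheaf on $B$. By flatness, it sits in an exact sequence
\[0\to Q\xrightarrow{\ \epsilon\ }\cQ\to Q\to0,\]
so $\ch(\cQ)=(0,2[\wt C],0)$. Let $\psi\colon V^{\vee}\otimes\oh_B\to\cQ$ be the restriction of \eqref{eq-family} along the inclusion $\oh_B\subset\oh_B[\epsilon]$.

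\medskip

\textbf{Step I}. \emph{The morphism $\psi$ is not surjective.}

The restriction of \eqref{eq-family} to $\{0\}\times T$ is the quotient of $V^{\vee}\otimes\CC[\epsilon]$ which defines the morphism $\wt f\circ(x_T,L_T)$. This morphism is constant, so the kernel is $U\otimes\CC[\epsilon]$ for a hyperplane $U\subset V^{\vee}$. Hence the composition
\[V^{\vee}\otimes\oh_B\xrightarrow{\ \psi\ }\cQ\twoheadrightarrow\cQ|_{\{0\}\times T}=(V^{\vee}/U)\otimes\CC[\epsilon]\]
has the one-dimensional image $V^{\vee}/U$, while its target has dimension two.

\medskip

\textbf{Step II}. \emph{The family \eqref{eq-family} is constant.}

Let $F$ be the kernel of $V^{\vee}\otimes\oh_B\twoheadrightarrow Q$. Then $\psi$ restricts to a morphism $\psi'\colon F\to\epsilon\cQ\cong Q$, and $\cok(\psi')\cong\cok(\psi)$ by the Snake Lemma. If $\psi'\neq0$, then its cokernel has finite support, since $Q$ is a line bundle on an integral curve. In this case, $\psi$ is surjective by Proposition \ref{prop-key}, which contradicts Step I. Therefore, $\psi'=0$.

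It follows that \eqref{eq-family} factors through a surjection $Q\otimes\CC[\epsilon]\to\cQ$. Both sides have the same Hilbert polynomial on $B$, so this is an isomorphism of quotients of $V^{\vee}\otimes\oh_{B\times T}$.

\medskip

\textbf{Step III}. \emph{The morphisms $x_T$ and $L_T$ are constant.}

Write $x_T=x+\epsilon u$, where $u$ is a translation invariant vector field on $B$. The scheme-theoretic support of $\cQ$ in $B\times T$ is the translate of $\wt C\times T$ by $-x_T$, and it is constant by Step II. This means that $u$ is tangent to $\wt C$ at every point. Since $\wt C$ has no non-zero vector fields, we get $u=0$, i.e.~$x_T$ is constant.

Now Step II says that the family $\varphi_T$ is constant. Hence so is the corresponding family of line subbundles of $W$. Its class in $\Pic^{-1}(C)(T)$ is the inverse of $L_T$, so $L_T$ is constant. This completes the proof.
\end{proof}

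\section{Invariants and Chern ratios}\label{sec-invariants}

Building on Theorem \ref{thm-embedding}, we now prove the remaining results stated in the introduction.

\subsection{Quotients of the bidisk}

The degree of the embedding is determined by the double point formula.

\begin{theorem}\label{thm-main}
Let $C$ be any smooth projective curve of genus two. Then there exist a smooth curve $C'$ of genus two and a connected \'etale cover $S\to C\times C'$ of degree $25$ such that $S$ embeds into $\PP^4$ with
\[d=30,\qquad H.K=100,\qquad K^2=200,\qquad c_2=100,\qquad \chi(\oh_S)=25.\]
In particular, the sectional genus of $S$ is $66$, its canonical class is ample, its signature is $0$, and its universal cover is the bidisk.
\end{theorem}

\begin{proof}
We choose a transcendental $\rho$ by Lemma \ref{lem-exist}, and let $S\subset\PP^4$ be the surface in Theorem \ref{thm-embedding}. By Proposition \ref{prop-theta-smooth}, the natural morphism
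\[S=(\wt C\times D)/G\to\wt C/G\times D/G'=C\times C'\]
is an \'etale cover of degree $25$ of a product of two curves of genus two. This gives all the statements except the values of $d$, $H.K$, and the sectional genus.

To compute these, consider the two \'etale covers
\[\begin{tikzcd}
& C_\rho\times D \arrow[dl] \arrow[dr] & \\
C\times D && S,
\end{tikzcd}\]
both of degree $125$. By the definition of $f$, the line bundle $\cN$ in \eqref{eq-N} and $\oh_S(H)$ have the same pull-back to $C_\rho\times D$. The same holds for the two canonical bundles. Therefore,
\[d=c_1(\cN)^2,\qquad H.K=c_1(\cN).K_{C\times D}.\]
Let $m:=-\deg\cM$. Then $\cN$ has degree $1$ on the curves $C\times\{L\}$ and degree $m$ on the curves $\{c\}\times D$. Using \eqref{eq-poincare} and $\theta.D=10$, we get
\[d=2m-20,\qquad H.K=\deg K_D+m\deg K_C=50+2m=d+70.\]
Now \eqref{eq-dp} reads
\[0=d^2-10d-5(d+70)-400+300=(d-30)(d+15).\]
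Thus $d=30$ and $H.K=100$, and the sectional genus is $1+(30+100)/2=66$.
\end{proof}

\begin{corollary}
The surface $S\subset\PP^4$ is aspherical and Kobayashi hyperbolic, with $q=4$ and $p_g=28$. It admits smooth fibrations over $C$ and over $C'$, whose fibers are curves of genus $26$ and degree $25$.
\end{corollary}

\begin{proof}
The first two properties hold for any compact free quotient of the bidisk. We have
\[H^1(\oh_S)=H^1(\oh_{\wt C})^G\oplus H^1(\oh_D)^G=H^1(\oh_C)\oplus H^1(\oh_{C'}),\]
so $q=4$ and $p_g=\chi(\oh_S)+q-1=28$. The fibers of $S\to C'$ are the Heisenberg curves. The fibers of $S\to C$ are isomorphic to $D$ and have degree $m=25$.
\end{proof}

\subsection{Chern ratios}

For $k\geq1$, let $F_k\colon\PP^4\to\PP^4$ be the morphism raising the coordinates to the $k$-th power, followed by a general projective transformation. For a smooth surface $Y\subset\PP^4$, we set $Y_k:=F_k^{-1}(Y)$.

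\begin{lemma}\label{lem-pullback}
Let $Y\subset\PP^4$ be a smooth surface of degree $d$ and signature $\sigma$. Then $Y_k$ is a smooth connected surface of degree $k^2d$, and we have
\begin{enumerate}
    \item $3\sigma(Y_k)=5k^2d-k^4(5d-3\sigma)$, and
    \item $c_1^2(Y_k)=k^4(2d^2+5d-3\sigma)-10k^3(H.K+5d)+25k^2d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scheme $Y_k$ is smooth of pure dimension two by Kleiman's theorem \cite[Theorem III.10.8]{Har77}, and it is connected because any two surfaces in $\PP^4$ meet. The morphism $Y_k\to Y$ has degree $k^4$. The pull-back of $N$ is the normal bundle of $Y_k$, and the pull-back of $H$ is $kH_k$, where $H_k$ is the hyperplane class of $Y_k$. This gives the degree, and (1) follows from \eqref{eq-sign}. For (2), we square the equality
\[K_{Y_k}=F_k^*(K+5H)-5H_k\]
and use $(K+5H)^2=2d^2+5d-3\sigma$, which also follows from \eqref{eq-sign}.
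\end{proof}

\begin{theorem}\label{thm-ratio}
For every $k\geq1$, there is a smooth surface of general type of degree $30k^2$ in $\PP^4$ with
\[c_1^2=50k^2(39k^2-50k+15),\qquad c_2=50k^2(21k^2-25k+6).\]
In particular, $13/7$ is a limit point of the Chern ratios of smooth surfaces in $\PP^4$.
\end{theorem}

\begin{proof}
Let $S$ be as in Theorem \ref{thm-main}. The surface $S_k$ is of general type, since it dominates $S$. By Lemma \ref{lem-pullback}, we have
\[c_1^2(S_k)=1950k^4-2500k^3+750k^2,\qquad c_1^2(S_k)-2c_2(S_k)=150k^2-150k^4,\]
which gives the stated values. The ratios tend to $13/7$, and none of them equals $13/7$ because $7c_1^2-13c_2=50k^2(27-25k)\neq0$.
\end{proof}

\begin{appendix}

\section{The signature of classical examples}\label{appendix-A}

In this appendix, we compute the signature for three classical constructions of surfaces of general type in $\PP^4$. These computations are not used in the proofs above. Recall that the Horrocks--Mumford bundle $\mathcal F$ has rank two, $c_1=5$, and $c_2=10$, and that its general section vanishes along an abelian surface \cite{HM73}.

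\begin{proposition}
Let $Y\subset\PP^4$ be a smooth surface.
\begin{enumerate}
    \item If $Y$ is a complete intersection of type $(a,b)$, then $3\sigma(Y)=ab(5-a^2-b^2)$.
    \item If $Y$ is the zero locus of a section of $\mathcal F(t)$, then $3\sigma(Y)=-2t(t+5)(t^2+5t+10)$.
    \item If $\sigma(Y)\leq1$, then $\sigma(Y_k)<0$ for all $k\geq2$.
\end{enumerate}
In particular, the surfaces of general type in (1) and (2) have negative signature.
\end{proposition}

\begin{proof}
If $Y$ is the zero locus of a section of a rank two bundle with Chern classes $c_1,c_2\in\ZZ$, then $K=(c_1-5)H$, and \eqref{eq-sign} gives
\[3\sigma(Y)=c_2(5-c_1^2+2c_2).\]
Taking $(c_1,c_2)=(a+b,ab)$ and $(5+2t,\,t^2+5t+10)$, we obtain (1) and (2). These surfaces are of general type exactly when $a+b\geq6$ and $t\geq1$, respectively, which gives the last statement. Finally, (3) follows from Lemma \ref{lem-pullback}(1), since $k^2(5d-3\sigma(Y))\geq4(5d-3)>5d$.
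\end{proof}

\begin{remark}
By Lemma \ref{lem-pullback}, the Chern ratios of the surfaces $Y_k$ tend to
\[\frac{2d^2+5d-3\sigma(Y)}{d^2+5d-3\sigma(Y)}\]
whenever the denominator is non-zero. Among the surfaces listed in the introduction, the largest value is $5/3$, attained for $d=10$ and $\sigma=0$. The surface of Theorem \ref{thm-main} has $d=30$ and $\sigma=0$, which gives $13/7$.
\end{remark}

\end{appendix}

\end{document}
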